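\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{a4wide,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\capa}{\mathrm{Cap}}
\newcommand{\out}{\mathrm{out}}

\begin{document}

\title[Local uniqueness at the critical level]{Local uniqueness at the critical level for the vacant set of random interlacements on $\Z^d$, $d\geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article concerns the vacant set of random interlacements on $\Z^d$, $d\ge3$, at and around its critical level $u_*$. We show that two distinct vacant clusters of a box of radius $N$ join a concentric box of radius $r$ to the boundary with probability at most $Cr^{3d}N^{-c}$. The bound involves no sprinkling and is uniform over compact intervals of positive levels, including those that contain $u_*$. It implies that the connectivity functions are H\"older continuous across the phase transition. The known proofs for Bernoulli percolation use independence and finite energy, and the vacant set has neither. We use instead a rewiring identity, which removes a long piece of a trajectory at polynomial cost, together with a family of conditionally independent loops contained in the trajectories.
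\end{abstract}

\maketitle

\section{Introduction}

In this article we prove a quantitative uniqueness theorem for the large clusters of the vacant set $\cV^u$ of random interlacements on $\Z^d$, $d\ge3$. It holds at the critical level $u_*$ and on both sides of it, with the same constants. To our knowledge it is the first estimate of this kind that does not degenerate as $u$ approaches $u_*$.

The critical level enters naturally into large deviations for the simple random walk. Chiarini and Nitzschner \cite{CN}, matching an upper bound of Sznitman \cite{Sz19}, show that the walk can produce a bulk deviation at optimal cost by imitating interlacements whose level varies in space. When the deviation concerns disconnection, the cost depends on the connectivity of $\cV^u$ at levels up to and including $u_*$. As they point out, a jump of the percolation function at $u_*$ is not expected, but has to be allowed for.

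Away from $u_*$ the vacant set is well understood. The transition is sharp \cite{DGRST}, so long vacant paths are very unlikely when $u>u_*$. Local uniqueness was proved for small $u$ in \cite{DRS} and for all $u<u_*$ in \cite{GRS}. None of these results applies at $u_*$. There one has Teixeira's theorem \cite{Te} that the infinite cluster is unique if it exists (see also \cite{MS}), whose proof gives no rate.

For Bernoulli percolation, a rate valid at criticality goes back to Aizenman, Kesten and Newman \cite{AKN}. Cerf \cite{Ce} extended it from neighbouring sites to boxes of polynomial size, and Hutchcroft \cite{Hu} proved a version for cluster volumes. These estimates are basic tools near the critical point. They underlie the correlation length bound of \cite{DKT}. They also form one of the two ingredients in the proof by Wu and Yang \cite{WY} that critical percolation has no infinite cluster, a theorem first obtained through the reduction of Kozma and Nitzan \cite{KN}, see \cite{BR}. The arguments in \cite{AKN,Ce,Hu} change the states of a few sites or edges and leave all others alone. This cannot be done for $\cV^u$, because every occupied site lies on a doubly infinite trajectory.

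We now state our results. Let $B_r$ be the sup-norm ball of radius $r$ around the origin in $\Z^d$ and $S_r$ the corresponding sphere. For integers $1\le r\le N$, set
\begin{equation}\label{eq:arm}
\cA^u(r,N)=\{\text{two distinct clusters of $\cV^u\cap B_N$ meet both $B_r$ and $S_N$}\}.
\end{equation}
We prove in Theorem~\ref{thm:main} that there is $c_0=c_0(d)>0$ such that, for all $0<u_0<u_1<\infty$,
\begin{equation}\label{eq:intro}
\sup_{u\in[u_0,u_1]}\bbP[\cA^u(r,N)]\le C(d,u_0,u_1)\,r^{3d}N^{-c_0}.
\end{equation}
In particular, with probability at least $1-CN^{-c_0/2}$, at most one cluster of $\cV^{u_*}\cap B_N$ joins the box of radius $N^{c_0/(6d)}$ to $S_N$. This is the counterpart of Cerf's theorem.

As an application, let $\tau_u(x,y)$ be the probability that $x$ and $y$ are connected in $\cV^u$. We show in Corollary~\ref{cor:holder} that
\begin{equation}\label{eq:introholder}
|\tau_u(x,y)-\tau_v(x,y)|\le Cr^{3d}|u-v|^{c_0/(d-1)},\qquad x,y\in B_r,\quad u,v\in[u_0,u_1].
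\end{equation}
The same corollary bounds the probability that two distinct clusters of large volume meet $B_r$, which gives Teixeira's theorem with a rate. In Corollary~\ref{cor:bulk} we extend the formula of \cite{CN} to a non-local quantity, the number of pairs of sites at a given displacement that the walk separates.

We do not prove that the percolation function is continuous at $u_*$, which remains the main question about the critical level. The bound \eqref{eq:intro} corresponds to the one-box estimate of \cite{WY}, with a much smaller exponent, and we have no substitute for their middle-box inequality.

Let us outline the proof of \eqref{eq:intro}. Suppose that $x,y\in B_r$ lie in distinct large clusters with a probability that is not too small. By reflection and positive association, they are then connected inside $B_{4r}$ with a probability that is not too small either. The two events exclude each other. A covariance identity turns this into a lower bound on the probability that \emph{one} additional trajectory $\gamma$, passing through $B_{4r}$ at time $0$, cuts a cluster into two large parts. We bound this probability from above by adding $\gamma$ in two stages.

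We first add the two ends $\{\gamma(t):|t|\ge m\}$, where $m$ is a small power of $N$. Their starting points are spread out, and for this reason they hardly affect any increasing event. We then add the middle part. With high probability, this part can be closed into a loop by segments of boundedly many other trajectories. If we take the loop out and join the loose ends in pairs, we obtain complete trajectories again, at a cost that is polynomial in $m$. This reduces the problem to the effect of an additional \emph{loop}. Finally, a random walk consists of a skeleton decorated with conditionally independent loops, and the martingale argument of \cite{AKN} can be run on these loops in place of the sites.

Several of the ingredients have precedents. The cluster count in Section~\ref{sec:loop} and its treatment by exploration follow \cite{AKN,Hu}, in the form given in \cite{WY}. The reflection argument is taken from \cite{Ce}. The construction of connecting segments in the appendix adapts the capacity method of R\'ath and Sapozhnikov \cite{RS}. Exchanging pieces of paths at common points is familiar from loop soups \cite{We}, and a qualitative rerouting through other trajectories appears in \cite{MS}.

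Section~\ref{sec:prelim} collects notation and three general lemmas. Section~\ref{sec:loop} bounds the effect of an additional loop, and Section~\ref{sec:parts} treats the ends and the middle of a trajectory. The main theorem and its applications are in Section~\ref{sec:main}. The appendix contains the proof of Lemma~\ref{lem:chain}.

Throughout, $0<u_0<u_1<\infty$ are fixed and $u\in[u_0,u_1]$. The letters $c,C$ denote positive constants that depend only on $d,u_0,u_1$, and whose values may differ between occurrences.

\section{Preliminaries}\label{sec:prelim}

In this section we recall the facts about random walks and interlacements that we need. We then derive a Palm formula, a covariance bound and a lower bound on connection probabilities.

We write $|x|$ for the sup-norm of $x\in\Z^d$ and $B(x,r)=x+B_r$. The clusters of $U\subseteq\Z^d$ are its nearest-neighbour connected components, and ``$x\leftrightarrow y$ in $U$'' means that $x$ and $y$ belong to the same one. In set operations a path stands for its range.

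Let $X$ be the discrete-time simple random walk, with law $P_x$, transition probabilities $p_t$ and Green function $g=\sum_{t\ge0}p_t$. For finite $K$, let $e_K$ be the equilibrium measure and $\capa(K)$ its total mass. The following facts are standard, see \cite{LL}. We have $\capa(B_N)\le CN^{d-2}$ and
\begin{equation}\label{eq:heat}
p_t(x,y)\le C(1+t)^{-d/2},\qquad g(x,y)\ge c(1+|x-y|)^{2-d},
\end{equation}
while $p_n(0,0)\ge cn^{-d/2}$ for even $n\ge2$. In particular,
\begin{equation}\label{eq:green}
E_x[g(X_t,y)]=\sum_{s\ge t}p_s(x,y)\le C(1+t)^{1-d/2}.
\end{equation}
For every probability measure $\sigma$ on $K$,
\begin{equation}\label{eq:cap}
P_x[X\text{ visits }K]=\sum_yg(x,y)e_K(y),\qquad \frac1{\capa(K)}\le\sum_{y,y'}\sigma(y)\sigma(y')g(y,y').
\end{equation}

Let $W$ be the set of nearest-neighbour paths $w:\Z\to\Z^d$ that tend to infinity in both directions. A \emph{trajectory} is an element of the quotient $W^*$ of $W$ by time shifts. Let $\gamma_z$ be a two-sided simple random walk with $\gamma_z(0)=z$, so that its past and its future are independent walks from $z$.

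The interlacement intensity \cite{Sz10} is the measure $\mu$ on $W^*$ with the following property. For every finite $K$, its restriction to the trajectories that visit $K$ is the image of
\begin{equation}\label{eq:mu}
\sum_{z\in K}\bbP\big[\gamma_z\in\cdot\,,\ \gamma_z(t)\notin K\text{ for all }t<0\big].
\end{equation}
Let $\omega$ be a Poisson process on $W^*$ with intensity $u\mu$. The vacant set $\cV=\cV^u=\cV(\omega)$ consists of the sites that no trajectory of $\omega$ visits. Auxiliary walks and loops are always independent of $\omega$, and $\bbP$ governs all of them.

By \eqref{eq:mu}, the number of trajectories of $\omega$ that visit $K$ is Poisson with mean $u\capa(K)$. From their first entrance into $K$ onwards, they are independent simple random walks with initial law $e_K/\capa(K)$. Thus the total number $L_z$ of visits of $\omega$ to $z$ is a Poisson sum of geometric variables, and
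\begin{equation}\label{eq:L}
\bbE[e^{cL_z}]\le C.
\end{equation}
The law of $\cV$ is invariant under the isometries of $\Z^d$. We regard events for $\cV$ as collections of subsets of $\Z^d$. Increasing events are positively correlated, by the Harris--FKG inequality for Poisson processes \cite[Chapter 20]{LP}.

\begin{lemma}\label{lem:palm}
For measurable $f:W\to[0,\infty)$,
\begin{equation}\label{eq:rooted}
\int\sum_{t\in\Z}f\big(w(t+\cdot)\big)\,\mu(dw)=\sum_{z\in\Z^d}\bbE[f(\gamma_z)].
\end{equation}
Let $z_1,\dots,z_k\in\Z^d$ and let $\gamma^1,\dots,\gamma^k$ be independent two-sided walks with $\gamma^i(0)=z_i$. For measurable $f\ge0$,
\begin{equation}\label{eq:mecke}
\bbE\Big[\sum_{w_1,\dots,w_k}f(\omega;w_1,\dots,w_k)\Big]=u^k\,\bbE\Big[f\Big(\omega+\sum_{i=1}^k\delta_{\gamma^i};\gamma^1,\dots,\gamma^k\Big)\Big],
\end{equation}
where the sum runs over paths $w_i\in W$ with $w_i(0)=z_i$ that represent distinct trajectories of $\omega$. In particular,
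\begin{equation}\label{eq:bias}
u^k\,\bbE\Big[f\Big(\omega+\sum_{i=1}^k\delta_{\gamma^i}\Big)\Big]\le\bbE[L_{z_1}\cdots L_{z_k}f(\omega)],
\end{equation}
with equality for $k=1$.
\end{lemma}

\begin{proof}
To prove \eqref{eq:rooted} we may assume that $f(w)=0$ unless $w(0)=z$. By \eqref{eq:mu} with $K=\{z\}$, the left side equals
\[
\sum_{t\ge0}\bbE\big[f(\gamma_z(t+\cdot));\ \gamma_z(s)\ne z\text{ for all }s<0\big].
\]
The increments of $\gamma_z$ form a doubly infinite i.i.d.\ sequence. So the term of index $t$ is the expectation of $f(\gamma_z)$ on the event that the first visit to $z$ occurs at time $-t$. Summing over $t$ gives \eqref{eq:rooted}. The multivariate Mecke equation \cite[Chapter 4]{LP}, followed by \eqref{eq:rooted} in each variable, gives \eqref{eq:mecke}. The sum in \eqref{eq:mecke} has at most $L_{z_1}\cdots L_{z_k}$ terms, and exactly $L_{z_1}$ terms if $k=1$. This gives \eqref{eq:bias}.
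\end{proof}

The next lemma replaces the step, in the Bernoulli case, of opening a path between two clusters. Its proof is a form of the covariance identity for Poisson processes \cite[Chapter 20]{LP}.

\begin{lemma}\label{lem:cov}
Let $K\subseteq\Lambda$ be finite. Let $D$ and $G$ be disjoint events such that $D$ depends only on $\cV\cap\Lambda$, while $G$ is increasing and depends only on $\cV\cap K$. Then
\[
\bbP[\cV\in D]\,\bbP[\cV\in G]\le u\sum_{z\in K}\bbP[\cV\notin D,\ \cV\setminus\gamma_z\in D].
\]
\end{lemma}

\begin{proof}
Let $\mu_\Lambda$ be the finite measure obtained by restricting $\mu$ to the trajectories that visit $\Lambda$. Write $\nabla_wf(\omega)=f(\omega+\delta_w)-f(\omega)$. For bounded $f$ and a Poisson process of intensity $s\mu_\Lambda$, the derivative in $s$ of the expectation of $f$ is $\int\bbE[\nabla_wf]\,\mu_\Lambda(dw)$.

For $t\in[0,1]$, let $\alpha,\beta,\beta'$ be independent Poisson processes with intensities $tu\mu_\Lambda$, $(1-t)u\mu_\Lambda$ and $(1-t)u\mu_\Lambda$. Viewing $\one_D$ and $\one_G$ as functions of the point process, set
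\[
\phi(t)=\bbE[\one_D(\alpha+\beta)\,\one_G(\alpha+\beta')].
\]
Then $\phi(0)=\bbP[\cV\in D]\,\bbP[\cV\in G]$ and $\phi(1)=0$. Differentiating in the three intensities gives
\[
\phi'(t)=u\int\bbE\big[\nabla_w\one_D(\alpha+\beta)\,\nabla_w\one_G(\alpha+\beta')\big]\,\mu_\Lambda(dw).
\]
The second factor takes values in $\{-1,0\}$ and vanishes unless $w$ visits $K$. Hence
\[
-\phi'(t)\le u\int\one_{\{w\cap K\ne\varnothing\}}\,\bbP[\cV\notin D,\ \cV\setminus w\in D]\,\mu(dw).
\]
Bound the indicator by the number of visits of $w$ to $K$, apply \eqref{eq:rooted}, and integrate over $t$.
\end{proof}

We will take for $G$ a local connection. Let $\pi(r)$ be the probability that $0$ is connected to $S_r$ in $\cV$.

\begin{lemma}\label{lem:two}
For all integers $r\ge1$ and all $x,y\in B_r$,
\[
\bbP[x\leftrightarrow y\text{ in }\cV\cap B_{4r}]\ge c\big(r^{1-d}\pi(r)\big)^{2d}.
\]
\end{lemma}

\begin{proof}
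Let $1\le j\le r$ and let $e$ be one of the $2d$ coordinate unit vectors. By a union bound and symmetry, some $v\in S_j$ with $v\cdot e=j$ satisfies $\bbP[0\leftrightarrow v\text{ in }\cV\cap B_j]\ge cr^{1-d}\pi(r)$. The reflection in the hyperplane $\{z:z\cdot e=j\}$ fixes $v$ and sends $0$ to $2je$. Positive correlation therefore gives
\[
\bbP[0\leftrightarrow2je\text{ in }\cV\cap B_{3j}]\ge\big(cr^{1-d}\pi(r)\big)^2.
\]
At most $d$ displacements of this form lead from $x$ to a point of $B(y,1)$ through points of $B_r$. Moreover $\bbP[B(y,1)\subseteq\cV]=e^{-u\capa(B_1)}\ge c$. The claim follows from positive correlation again.
\end{proof}

\section{The effect of an additional loop}\label{sec:loop}

The aim of this section is to show that attaching a random loop to a trajectory rarely cuts a cluster into two large parts. We measure such cuts by a weighted count of clusters.

Fix an integer $M\ge4$ and put $\Lambda=B_M$. For $U\subseteq\Z^d$, the \emph{cells} of $U$ are the clusters of $U\cap\Lambda$ together with the singletons of $\Lambda\setminus U$. They partition $\Lambda$. A cell is \emph{large} if it has at least $\ell=M/4$ sites. Define
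\[
\Phi(U)=\sum_{\text{cells }\cC\text{ of }U}\min\{|\cC|/\ell,\,1\}.
\]
If $U'\subseteq U$, then the cells of $U'$ refine those of $U$, and subadditivity gives $\Phi(U')\ge\Phi(U)$. In the same situation,
\begin{equation}\label{eq:jump}
\Phi(U')\ge\Phi(U)+1\quad\text{if some cell of $U$ contains two distinct large cells of $U'$}.
\end{equation}

\begin{prop}\label{prop:loop}
Let $n\ge2$ be even. For $z\in\Lambda$, let $\lambda_z$ be a uniformly chosen nearest-neighbour path of length $n$ from $z$ to $z$, independent of $\gamma_z$. Then
\begin{equation}\label{eq:loop}
\sum_{z\in\Lambda}\bbE\big[\Phi(\cV\setminus(\gamma_z\cup\lambda_z))-\Phi(\cV\setminus\gamma_z)\big]\le Cn^{d+1}|\Lambda|M^{-1/3}.
\end{equation}
\end{prop}

\begin{proof}
Put $\Delta_z=\bbE[\Phi(\cV\setminus\lambda_z)\mid\omega]-\Phi(\cV)\ge0$. By the equality case of \eqref{eq:bias}, the left side of \eqref{eq:loop} is $u^{-1}\bbE[\sum_{z\in\Lambda}L_z\Delta_z]$.

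Consider the trajectories that visit $\Lambda$, from their first entrance onwards, with time $0$ at that entrance. These independent walks determine $\cV\cap\Lambda$ and $(L_z)_{z\in\Lambda}$. Write $L_z=\sum_{j=0}^{n-1}L_z^j$, where $L_z^j$ counts the visits at times congruent to $j$ modulo $n$. It suffices to prove, for each $j$, that
\begin{equation}\label{eq:phase}
\bbE\Big[\sum_{z\in\Lambda}L_z^j\Delta_z\Big]\le Cn^d|\Lambda|M^{-1/3}.
\end{equation}

\smallskip
\emph{Step 1: independent loops.} Cut each walk, after its first $j$ steps, into consecutive blocks of $n$ steps. The increments of the blocks are i.i.d., and a block is closed (it ends where it starts) with probability $p=p_n(0,0)$. The \emph{skeleton} is the family of walks that remains when all closed blocks are deleted.

To each non-closed block we associate a \emph{slot} $s$. Its location $z_s$ is the starting point of the block, which is determined by the skeleton. Its content is the list of consecutive closed blocks that immediately precede the block. Given the skeleton, the contents of the slots are independent. The list in slot $s$ has a length $J_s$ with $\bbP[J_s=i]=(1-p)p^i$ for $i\ge0$, and its entries are independent copies of $\lambda_{z_s}$. Since $L_z^j$ counts the blocks that start at $z$,
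\begin{equation}\label{eq:slots}
L_z^j=\sum_{s:\,z_s=z}(J_s+1).
\end{equation}

Let $\Sigma$ be the finite set of slots located in $\Lambda$. Let $\widehat\bbE$ denote expectation conditional on the skeleton and on the contents of all slots outside $\Sigma$. For $s\in\Sigma$, put $\phi_i=\widehat\bbE[\Phi(\cV)\mid J_s=i]$. Removing an independent copy of $\lambda_{z_s}$ from $\cV$ has the same effect as lengthening the list in slot $s$ by one. Therefore
\begin{equation}\label{eq:parts}
\widehat\bbE[(J_s+1)\Delta_{z_s}]=\sum_{i\ge0}(i+1)(1-p)p^i(\phi_{i+1}-\phi_i)=\widehat\bbE[\xi_s\Phi(\cV)],\qquad \xi_s=\frac{1-p}pJ_s-1.
\end{equation}
The variables $\xi_s$ are conditionally i.i.d., with mean $0$ and variance $1/p$.

\smallskip
\emph{Step 2: localization.} Call $s$ \emph{near} a set if $z_s$ is within distance $n$ of it. The content of $s$ affects only sites within distance $n/2$ of $z_s$. Hence the collection of cells to which $s$ is not near does not depend on that content. These cells contribute nothing to $\widehat\bbE[\xi_s\Phi(\cV)]$. Let $\cC_v$ be the cell of $\cV$ that contains $v$, and let $h(\cC)$ be the sum of $\xi_s$ over the slots $s\in\Sigma$ near $\cC$. Then
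\begin{equation}\label{eq:cells}
\sum_{s\in\Sigma}\widehat\bbE[\xi_s\Phi(\cV)]=\widehat\bbE\Big[\sum_{\cC}\min\{|\cC|/\ell,1\}\,h(\cC)\Big]=\sum_{v\in\Lambda}\widehat\bbE\Big[\frac{h(\cC_v)}{\max\{\ell,|\cC_v|\}}\Big].
\end{equation}

\smallskip
\emph{Step 3: exploration.} Fix $v\in\Lambda$ and start from $A=\{v\}$. Reveal, one at a time and in a fixed order, the contents of the unrevealed slots of $\Sigma$ near $A$. As $n/2+1\le n$, this determines the states of the sites of $A$ and of their neighbours in $\Lambda$. If $v$ is occupied, stop. Otherwise add to $A$ its vacant neighbours in $\Lambda$, and repeat until $A$ no longer grows.

At the end $A=\cC_v$, and the revealed slots are exactly those of $\Sigma$ near $\cC_v$. Each slot is chosen before its content is seen. So the revealed values of $\xi$, continued by independent copies, form an i.i.d.\ sequence. If $Y_t$ denotes its partial sums, then $h(\cC_v)=Y_T$ for some $T\le Q|\cC_v|$, where
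\[
Q=1+\max_{x\in\Lambda}\#\{s\in\Sigma:s\text{ is near }\{x\}\}
\]
is determined by the skeleton. For $t_0\ge1$, Doob's $L^2$ inequality gives
\[
\widehat\bbE\Big[\sup_{t\ge0}\frac{|Y_t|}{\max\{t_0,t\}}\Big]\le\sum_{i\ge0}\frac1{2^it_0}\,\widehat\bbE\Big[\max_{t\le2^{i+1}t_0}|Y_t|\Big]\le\frac C{\sqrt{pt_0}}.
\]
Since $\max\{\ell,|\cC_v|\}\ge Q^{-1}\max\{Q\ell,T\}$, the choice $t_0=Q\ell$ bounds each term on the right of \eqref{eq:cells} by $C\sqrt{Q/(p\ell)}$.

Finally $Q\le1+(2n+1)^d\max_{z\in\Lambda}L_z$, so \eqref{eq:L} gives $\bbE[Q]\le Cn^d\log M$. By \eqref{eq:slots}--\eqref{eq:cells} and $p\ge cn^{-d/2}$, the left side of \eqref{eq:phase} is at most $Cn^{3d/4}|\Lambda|(\log M/M)^{1/2}$. This proves \eqref{eq:phase}.
\end{proof}

\section{The ends and the middle of a trajectory}\label{sec:parts}

We now pass from an additional loop to an additional trajectory. For an integer $m\ge2$, let
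\[
\gamma_z^{\out}=\{\gamma_z(t):|t|\ge m\}
\]
be the union of the two ends of $\gamma_z$. We first compare $\cV$ with $\cV\setminus\gamma_z^\out$, and then $\cV\setminus\gamma_z^\out$ with $\cV\setminus\gamma_z$. The order matters: once the middle part is given, the starting points of the ends are no longer spread out.

\subsection{The two ends}

\begin{lemma}\label{lem:ends}
For every increasing event $H$ and every $z\in\Z^d$,
\[
\bbP[\cV\in H,\ \cV\setminus\gamma_z^\out\notin H]\le Cm^{-(d-2)/4}.
\]
\end{lemma}

\begin{proof}
Let $\eta$ be a two-sided walk whose position at time $0$ has law $p_m(z,\cdot)$. By \eqref{eq:rooted}, its law on $W^*$ has density $\rho(w)=\sum_{t\in\Z}p_m(z,w(t))$ with respect to $\mu$. Hence
\[
\int\rho^2\,d\mu=\bbE[\rho(\eta)]=\sum_{t\in\Z}p_{2m+|t|}(z,z)\le Cm^{1-d/2}.
\]
By the Mecke equation, the law of $\omega+\delta_\eta$ has density $u^{-1}\int\rho\,d\omega$ with respect to the law of $\omega$. This density has variance $u^{-1}\int\rho^2\,d\mu$. So the two laws are at total variation distance at most $Cm^{-(d-2)/4}$. By the triangle inequality, the same holds when two independent copies $\eta,\eta'$ are added.

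Complete each end of $\gamma_z$ to a two-sided walk by an independent walk from its starting point. This realizes $\eta,\eta'$ with $\gamma_z^\out\subseteq\eta\cup\eta'$. Since $H$ is increasing, the probability in the statement is at most $\bbP[\cV\in H]-\bbP[\cV\setminus(\eta\cup\eta')\in H]$, and the claim follows.
\end{proof}

\subsection{The middle part}

We keep $M$, $\Lambda$ and $\Phi$ from Section~\ref{sec:loop}, and consider the events
\begin{equation}\label{eq:E}
E_z=\big\{\Phi(\cV\setminus\gamma_z)\ge\Phi(\cV\setminus\gamma_z^\out)+1\big\}.
\end{equation}

\begin{prop}\label{prop:middle}
If $2\le m\le M/4$, then
\[
\sum_{z\in B_{M/2}}\bbP[E_z]\le C|\Lambda|\big(m^{-1/8}+m^{5d+3}M^{-1/6}\big).
\]
\end{prop}

A trajectory without its middle part has two loose ends, so Proposition~\ref{prop:loop} does not apply to it. We repair this by removing more. Put $k=2d$. A \emph{return chain} for $\gamma_z$ consists of integers
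\[
a,b\in[m,2m],\qquad n_1,\dots,n_k\in[0,m^2],
\]
and paths $w_1,\dots,w_k\in W$ that represent distinct trajectories of $\omega$, such that
\begin{equation}\label{eq:chain}
w_1(0)=\gamma_z(b),\qquad w_{i+1}(0)=w_i(n_i)\ \text{ for }1\le i<k,\qquad w_k(n_k)=\gamma_z(-a).
\end{equation}
We call $(a,b,n_1,\dots,n_k)$ the \emph{type} of the chain. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:chain}
A return chain for $\gamma_z$ exists with probability at least $1-Cm^{-1/8}$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:middle}]
Fix a type, put $n=a+b+n_1+\dots+n_k$, and let $Z_z$ be the number of return chains of this type for $\gamma_z$. We claim that
\begin{equation}\label{eq:type}
\sum_{z\in B_{M/2}}\bbE[Z_z\one_{E_z}]\le Cn^{(d+1)/2}|\Lambda|M^{-1/6}.
\end{equation}
There are at most $Cm^{2k+2}$ types, and $n\le Cm^2$. As $2k+2+d+1=5d+3$, the proposition follows from \eqref{eq:type} and Lemma~\ref{lem:chain}. By parity $Z_z=0$ for odd $n$, so we assume that $n$ is even.

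We apply \eqref{eq:mecke} conditionally on $\gamma_z$, and sum over the starting points $w_i(0)$. This produces a factor $u^k$ and replaces $w_1,\dots,w_k$ by independent two-sided walks $\gamma^1,\dots,\gamma^k$, which are added to $\omega$. When these walks satisfy \eqref{eq:chain}, the segments
\[
\gamma_z[0,b],\quad\gamma^1[0,n_1],\quad\dots,\quad\gamma^k[0,n_k],\quad\gamma_z[-a,0]
\]
concatenate to a path $\lambda$ of length $n$ from $z$ to $z$. Conversely, each such path determines the segments and their starting points, and it has weight $(2d)^{-n}$.

The path $\lambda$ has $k+1$ junctions, namely $y_i=\gamma^i(0)$ for $1\le i\le k$ and $y_{k+1}=\gamma_z(-a)$. Given $\lambda$, what remains of $\gamma_z,\gamma^1,\dots,\gamma^k$ is a family of $2k+2$ independent one-sided walks. Two of them start at each junction: the future of the path whose segment ends there, and the past of the path whose segment begins there. Joining these pairs gives independent two-sided walks $\eta^1,\dots,\eta^{k+1}$ with $\eta^i(0)=y_i$. Set $\cV'=\cV\setminus(\eta^1\cup\dots\cup\eta^{k+1})$. Because $a,b\ge m$,
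\[
\cV'\setminus\lambda=\cV\setminus(\gamma^1\cup\dots\cup\gamma^k\cup\gamma_z),\qquad \cV'\supseteq\cV\setminus(\gamma^1\cup\dots\cup\gamma^k\cup\gamma_z^\out).
\]
By the monotonicity of $\Phi$, the event $E_z$ for the configuration $\omega+\sum_i\delta_{\gamma^i}$ thus implies $\Phi(\cV'\setminus\lambda)\ge\Phi(\cV')+1$. We obtain
\begin{equation}\label{eq:rewire}
\bbE[Z_z\one_{E_z}]\le\sum_\lambda(2d)^{-n}\,u^k\,\bbP\big[\Phi(\cV'\setminus\lambda)\ge\Phi(\cV')+1\big],
\end{equation}
where the sum runs over the paths of length $n$ from $z$ to $z$.

For fixed $\lambda$, define
\begin{align*}
f(\omega)&=\bbP\big[\Phi(\cV(\omega)\setminus(\eta^1\cup\lambda))\ge\Phi(\cV(\omega)\setminus\eta^1)+1\,\big|\,\omega\big],\\
\Delta(y_1,\lambda)&=\bbE\big[\Phi(\cV\setminus(\eta^1\cup\lambda))-\Phi(\cV\setminus\eta^1)\big].
\end{align*}
Then $0\le f\le1$ and $\bbE[f]\le\Delta(y_1,\lambda)$. We apply \eqref{eq:bias} to the $k$ walks $\eta^2,\dots,\eta^{k+1}$, followed by the Cauchy--Schwarz inequality and \eqref{eq:L}. This gives
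\[
u^k\,\bbP\big[\Phi(\cV'\setminus\lambda)\ge\Phi(\cV')+1\big]\le\bbE[L_{y_2}\cdots L_{y_{k+1}}f]\le C\Delta(y_1,\lambda)^{1/2}.
\]

Now sum \eqref{eq:rewire} over $z\in B_{M/2}$, and shift each $\lambda$ cyclically so that it starts at $y_1=\lambda(b)$. This map is injective and preserves the range. Moreover $y_1\in\Lambda$, since $b\le2m\le M/2$. The total weight of the closed paths from a given point is $p_n(0,0)\le1$. Hence
\[
\sum_{z\in B_{M/2}}\bbE[Z_z\one_{E_z}]\le C\sum_{y\in\Lambda}\bbE\big[\Delta(y,\lambda_y)^{1/2}\big]\le C|\Lambda|^{1/2}\Big(\sum_{y\in\Lambda}\bbE[\Delta(y,\lambda_y)]\Big)^{1/2}.
\]
The last sum is the left side of \eqref{eq:loop}, and \eqref{eq:type} follows.
\end{proof}

\section{Local uniqueness}\label{sec:main}

In this section we combine Lemmas~\ref{lem:cov}, \ref{lem:two} and \ref{lem:ends} with Proposition~\ref{prop:middle} to prove the main theorem. Its consequences follow in Subsection~\ref{subsec:app}.

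\subsection{Proof of the main estimate}

Recall the event $\cA^u(r,N)$ from \eqref{eq:arm}.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and $c_0=1/\big(48(5d+4)(2d+1)\big)$. For all $0<u_0<u_1<\infty$ there is $C=C(d,u_0,u_1)$ such that
\[
\bbP[\cA^u(r,N)]\le Cr^{3d}N^{-c_0}
\]
for all $u\in[u_0,u_1]$ and all integers $1\le r\le N$.
\end{theorem}

\begin{proof}
Put $M=\lfloor N/2\rfloor$, $\Lambda=B_M$ and $m=\lfloor M^{1/(30d+24)}\rfloor$. After increasing $C$, we may assume that $M\ge16r$ and $2\le m\le M/4$. Fix $x,y\in B_r$. Let $q$ be the probability that $x$ and $y$ lie in distinct clusters of $\cV\cap B_N$ that both meet $S_N$.

For $v\in B_{M/4}$, define the events
\begin{align*}
D_v&=\{x+v\text{ and }y+v\text{ lie in distinct clusters of $\cV\cap\Lambda$, each with at least $M/4$ sites}\},\\
G_v&=\{x+v\leftrightarrow y+v\text{ in }\cV\cap B(v,4r)\},\\
H_v&=\{x+v\leftrightarrow y+v\text{ in }\cV\cap\Lambda\}.
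\end{align*}
We have $B(v,4r)\subseteq B_{M/2}$ and $\Lambda\subseteq B(v,N)$. So $D_v$ and $G_v$ are disjoint, and the translate by $v$ of the event defining $q$ implies $D_v$. Also $q\le\pi(r)$, because $N\ge2r$. Lemmas~\ref{lem:two} and \ref{lem:cov} now give
\begin{equation}\label{eq:first}
c\,r^{-2d(d-1)}q^{2d+1}\le\bbP[\cV\in D_v]\,\bbP[\cV\in G_v]\le u\sum_{z\in B(v,4r)}\bbP[\cV\notin D_v,\ \cV\setminus\gamma_z\in D_v].
\end{equation}

Suppose that $\cV\setminus\gamma_z\in D_v$ and $\cV\notin D_v$. Both $x+v$ and $y+v$ then lie in large clusters of $\cV\cap\Lambda$. These clusters must coincide, so $\cV\in H_v$. If also $\cV\setminus\gamma_z^\out\in H_v$, then $E_z$ occurs by \eqref{eq:jump}. The probability of the other case is bounded by Lemma~\ref{lem:ends}. Hence
\[
\bbP[\cV\notin D_v,\ \cV\setminus\gamma_z\in D_v]\le Cm^{-1/4}+\bbP[E_z].
\]

We insert this in \eqref{eq:first} and average over $v\in B_{M/4}$. Each $z$ appears for at most $Cr^d$ values of $v$, and $|B_{M/4}|\ge c|\Lambda|$. By Proposition~\ref{prop:middle} and $m^{5d+4}\le M^{1/6}$,
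\[
r^{-2d(d-1)}q^{2d+1}\le Cr^d\big(m^{-1/8}+m^{5d+3}M^{-1/6}\big)\le Cr^dm^{-1/8}\le Cr^dN^{-(2d+1)c_0}.
\]
Thus $q\le Cr^dN^{-c_0}$. Summing over $x,y\in B_r$ completes the proof.
\end{proof}

\subsection{Applications of Theorem~\ref{thm:main}}\label{subsec:app}

We begin with three statements about the clusters of $\cV^u$ in the whole lattice.

\begin{corollary}\label{cor:holder}
Let $u,v\in[u_0,u_1]$, let $1\le r\le N$ and $n\ge1$ be integers, and let $x,y\in B_r$.
\begin{itemize}
\item[i)] The probability that $x\leftrightarrow y$ in $\cV^u$ but not in $\cV^u\cap B_N$ is at most $Cr^{3d}N^{-c_0}$.
\item[ii)] The probability that two distinct clusters of $\cV^u$ with at least $n$ sites each meet $B_r$ is at most $Cr^{3d}n^{-c_0/d}$.
\item[iii)] $|\tau_u(x,y)-\tau_v(x,y)|\le Cr^{3d}|u-v|^{c_0/(d-1)}$.
\end{itemize}
\end{corollary}

\begin{proof}
The event in i) is contained in $\cA^u(r,N)$. So is the event in ii) whenever $N\ge r$ and $(2N+1)^d<n$. We take the largest such $N$; if there is none, the bound is trivial.

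For iii), let $u<v$, and obtain $\cV^v$ from $\cV^u$ by adding an independent Poisson process of intensity $(v-u)\mu$. The two sets agree in $B_N$ except with probability at most $(v-u)\capa(B_N)$. By i),
\[
|\tau_u(x,y)-\tau_v(x,y)|\le Cr^{3d}N^{-c_0}+C(v-u)N^{d-2}.
\]
This also holds trivially for $N<r$. Choose $N=\lceil(v-u)^{-1/(d-1)}\rceil$.
\end{proof}

Letting $n$ tend to infinity in ii) recovers the uniqueness of the infinite cluster at every level.

We finally return to the random walk. For a continuous function $\vartheta:[0,\infty)\to[0,1]$ and $\nu\in(0,1)$, set
\[
I_\vartheta(\nu)=\inf\Big\{\frac1{2d}\int_{\R^d}|\nabla\varphi|^2\,dx:\ \varphi\in C_0^\infty(\R^d),\ 2^{-d}\int_{[-1,1]^d}\vartheta(\varphi^2)\,dx>\nu\Big\}.
\]
Let $\mathcal U$ be the set of sites that the simple random walk from $0$ never visits. We use the following case of \cite[Theorem 6.1 and Remark 6.2]{CN}, whose upper bound is due to \cite{Sz19}. Let $F$ be a decreasing event that depends on finitely many sites, with $\varnothing\in F$ and $\Z^d\notin F$, and put $\vartheta_F(u)=\bbP[\cV^u\in F]$. Then, for $\nu\in(0,1)$,
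\begin{equation}\label{eq:CN}
\lim_{N\to\infty}\frac1{N^{d-2}}\log P_0\big[\#\{x\in B_N:\mathcal U-x\in F\}>\nu|B_N|\big]=-I_{\vartheta_F}(\nu).
\end{equation}

\begin{corollary}\label{cor:bulk}
For every $y\in\Z^d$, formula \eqref{eq:CN} also holds for the event $F$ that $0$ and $y$ are not connected. In this case $\vartheta_F(u)=1-\tau_u(0,y)$.
\end{corollary}

\begin{proof}
For an integer $r>|y|$, let $F_r^+$ be the event that $0$ and $y$ are not connected inside $B_r$. Let $F_r^-$ be the event that, in addition, one of them is not connected to $S_r$. Both events satisfy the hypotheses of \eqref{eq:CN}, and $F_r^-\subseteq F\subseteq F_r^+$.

The probability of $F_r^+\setminus F_r^-$ tends to $0$ as $r\to\infty$, uniformly on compact intervals of positive levels, by Theorem~\ref{thm:main}. It is also at most $\min\{u\capa(B_{|y|}),e^{-u\capa(\{0\})}\}$. So its supremum $\varepsilon_r$ over all $u\ge0$ tends to $0$, and $\vartheta=\vartheta_F$ is continuous. By \eqref{eq:CN} for $F_r^\pm$, the lower and upper limits in \eqref{eq:CN} for $F$ lie between $-I_\vartheta(\nu+\varepsilon_r)$ and $-I_\vartheta(\nu-\varepsilon_r)$.

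It remains to check that $I_\vartheta$ is continuous, which we do as in \cite[Section 3]{CN}. Right continuity follows from the strict inequality in the constraint. For left continuity, take near-minimizers for levels increasing to $\nu$. A subsequence converges almost everywhere to a function $\varphi\in D^{1,2}(\R^d)$ of energy at most $I_\vartheta(\nu-)$, for which the average of $\vartheta(\varphi^2)$ is at least $\nu$. The function $\vartheta$ is strictly increasing, because
\[
\vartheta(u+h)-\vartheta(u)\ge\bbP[B_{|y|}\subseteq\cV^u]\,\bbP[0\notin\cV^h]>0\qquad\text{for }h>0.
\]
So for $\delta>0$ the function $(1+\delta)\varphi$ satisfies the strict constraint. Since $C_0^\infty(\R^d)$ is dense in $D^{1,2}(\R^d)$, we get $I_\vartheta(\nu)\le(1+\delta)^2I_\vartheta(\nu-)$. Letting $\delta$ tend to $0$ concludes the proof.
\end{proof}

This last proof needs only the convergence $\varepsilon_r\to0$. The rate in Theorem~\ref{thm:main} shows in addition that the function $\vartheta_F$ in the variational problem is H\"older continuous across $u_*$.

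\appendix

\section{Proof of Lemma~\ref{lem:chain}}

Put $R=\sqrt m$. We may assume that $R$ is larger than a constant. We grow sets of increasing capacity, one generation of trajectories at a time, as in \cite{RS}.

We first bound the capacity of a union of walks. Let $X^1,\dots,X^j$ be independent simple random walks with arbitrary starting points, and let $A=\bigcup_iX^i[m,2m]$. Let $\sigma$ be the average of the point masses at $X^i_t$ over $1\le i\le j$ and $m\le t\le2m$. By \eqref{eq:green}, for $t,t'\in[m,2m]$ and $i\ne i'$,
\[
\bbE[g(X^i_t,X^i_{t'})]\le C(1+|t-t'|)^{-1/2},\qquad\bbE[g(X^i_t,X^{i'}_{t'})]\le CR^{2-d}.
\]
So \eqref{eq:cap} gives $\bbE[1/\capa(A)]\le C\big((jR)^{-1}+R^{2-d}\big)$. By Markov's inequality,
\begin{equation}\label{eq:growth}
\bbP\big[\capa(A)<R^{-1/4}\min\{jR,R^{d-2}\}\big]\le CR^{-1/4}.
\end{equation}

Let $A_0=\gamma_z[m,2m]$ and $A'=\gamma_z[-2m,-m]$. By \eqref{eq:growth} with $j=1$, both sets have capacity at least $R^{3/4}$, except with probability $CR^{-1/4}$. Write $\omega=\omega_1+\dots+\omega_k$ with independent Poisson processes of intensity $(u/k)\mu$, and define
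\[
\alpha_0=\tfrac34,\qquad\alpha_i=\min\{\alpha_{i-1}+\tfrac12,\ d-\tfrac94\}.
\]

Let $1\le i<k$. Suppose that $A_{i-1}$ has been constructed independently of $\omega_i,\dots,\omega_k$, and that $\capa(A_{i-1})\ge R^{\alpha_{i-1}}$. The number of trajectories of $\omega_i$ that visit $A_{i-1}$ is Poisson with mean at least $cR^{\alpha_{i-1}}$. By Chebyshev's inequality it is at least $j=\lceil R^{\alpha_{i-1}-1/4}\rceil$, except with probability $CR^{-3/4}$. Select $j$ of these trajectories uniformly at random. Let $A_i$ be the set of sites that they visit between $m$ and $2m$ steps after their first entrance into $A_{i-1}$. By \eqref{eq:growth}, $\capa(A_i)\ge R^{\alpha_i}$ except with probability $CR^{-1/4}$. Since $k=2d$, we have $\alpha_{k-1}=d-9/4$.

The construction uses at most $CR^d$ walks of $2m$ steps. The probability that one of them moves farther than $R^{1+1/(4d)}$ from its starting point is at most $CR^d\exp(-cR^{1/(2d)})$. So, outside an event of probability at most $CR^{-1/4}$,
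\[
\capa(A_{k-1})\ge R^{d-9/4},\qquad\capa(A')\ge R^{3/4},\qquad A_{k-1}\cup A'\subseteq B\big(z,kR^{1+1/(4d)}\big).
\]
Assume that these three properties hold. By \eqref{eq:heat}--\eqref{eq:cap}, for every $x\in A_{k-1}$,
\begin{align*}
P_x[X\text{ visits $A'$ by time }m^2]&\ge\sum_ye_{A'}(y)\big(g(x,y)-E_x[g(X_{m^2},y)]\big)\\
&\ge\capa(A')\big(cR^{2-d-1/4}-CR^{2(2-d)}\big)\ge cR^{5/2-d}.
\end{align*}
Consider the trajectories of $\omega_k$ that visit $A'$ within $m^2$ steps after their first entrance into $A_{k-1}$. Their number is Poisson with mean at least $cR^{d-9/4}R^{5/2-d}=cR^{1/4}$. So one of them exists, except with probability at most $\exp(-cR^{1/4})$.

Call it $w_k$, with time $0$ at its entrance into $A_{k-1}$. The point $w_k(0)$ equals $w_{k-1}(n_{k-1})$ for some $n_{k-1}\in[m,2m]$ and some selected trajectory $w_{k-1}$ of $\omega_{k-1}$, parametrized from its entrance into $A_{k-2}$. Continuing backwards, we reach a trajectory $w_1$ with $w_1(0)\in A_0$. The trajectories are distinct, because they come from different processes $\omega_i$, and they satisfy \eqref{eq:chain}. The total probability of failure is at most $CR^{-1/4}=Cm^{-1/8}$. \qed

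\begin{thebibliography}{99}

\bibitem{AKN} M.~Aizenman, H.~Kesten and C.~M.~Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.} 111 (1987), 505--531.

\bibitem{BR} A.~Blanc-Renaudie. Notes on Kozma and Nitzan's proof of $\theta(p_c)=0$. arXiv:2610.10502.

\bibitem{Ce} R.~Cerf. A lower bound on the two-arms exponent for critical percolation on the lattice. \emph{Ann. Probab.} 43 (2015), 2458--2480.

\bibitem{CN} A.~Chiarini and M.~Nitzschner. Lower bounds for bulk deviations for the simple random walk on $\Z^d$, $d\ge3$. arXiv:2312.17074.

\bibitem{DRS} A.~Drewitz, B.~R\'ath and A.~Sapozhnikov. Local percolative properties of the vacant set of random interlacements with small intensity. arXiv:1206.6635.

\bibitem{DGRST} H.~Duminil-Copin, S.~Goswami, P.-F.~Rodriguez, F.~Severo and A.~Teixeira. Phase transition for the vacant set of random walk and random interlacements. arXiv:2308.07919.

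\bibitem{DKT} H.~Duminil-Copin, G.~Kozma and V.~Tassion. Upper bounds on the percolation correlation length. arXiv:1902.03207.

\bibitem{GRS} S.~Goswami, P.-F.~Rodriguez and Y.~Shulzhenko. Strong local uniqueness for the vacant set of random interlacements. arXiv:2503.14497.

\bibitem{Hu} T.~Hutchcroft. Locality of the critical probability for transitive graphs of exponential growth. \emph{Ann. Probab.} 48 (2020), 1352--1371.

\bibitem{KN} G.~Kozma and S.~Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397.

\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem{LL} G.~F.~Lawler and V.~Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem{MS} Y.~Mu and A.~Sapozhnikov. Uniqueness of the infinite connected component for the vacant set of random interlacements on amenable transient graphs. arXiv:2304.09186.

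\bibitem{RS} B.~R\'ath and A.~Sapozhnikov. Connectivity properties of random interlacement and intersection of random walks. \emph{ALEA Lat. Am. J. Probab. Math. Stat.} 9 (2012), 67--83.

\bibitem{Sz10} A.-S.~Sznitman. Vacant set of random interlacements and percolation. \emph{Ann. of Math.} 171 (2010), 2039--2087.

\bibitem{Sz19} A.-S.~Sznitman. On bulk deviations for the local behavior of random interlacements. arXiv:1906.05809.

\bibitem{Te} A.~Teixeira. On the uniqueness of the infinite cluster of the vacant set of random interlacements. arXiv:0805.4106.

\bibitem{We} W.~Werner. On the spatial Markov property of soups of unoriented and oriented loops. In \emph{S\'eminaire de Probabilit\'es XLVIII}, Springer, 2016.

\bibitem{WY} W.~Wu and S.~Yang. A new proof for $\theta(p_c)=0$. arXiv:2612.32129.

\end{thebibliography}

\end{document}
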